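\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\Rt}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Transmission eigenvalues in acoustic and electromagnetic scattering
by penetrable obstacles with sign-changing contrast}
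\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interior transmission problem for a penetrable obstacle whose contrast $n-1$
changes sign on the boundary. Whether the transmission eigenvalues are discrete in this
situation is a long-standing question in inverse scattering theory. We prove that they are,
for both the Helmholtz and the Maxwell equations, whenever the contrast crosses zero
transversally along the boundary. The interior may be any bounded measurable medium.
Discreteness therefore holds for an open and dense set of real $C^1$ refractive indices, with
no sign condition. In the acoustic case we also show that, once the sign changes, the problem is
not Fredholm at any wave number, and that a generic medium has no transmission
eigenvalues at all, real or complex. Some hypothesis is needed for discreteness: we construct
a smooth refractive index whose transmission eigenvalues are dense in the positive axis.
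The main tool is a virial identity along a flow which preserves the obstacle.
\end{abstract}

\section{Introduction}

A time-harmonic acoustic or electromagnetic wave which meets a penetrable obstacle is normally
scattered by it. The exceptional case, in which the obstacle produces no scattered wave, leads to
a boundary value problem inside the obstacle. Many uniqueness proofs and reconstruction methods
for the inverse scattering problem rest on the properties of this interior problem.

Let $D\subset\R^3$ be a bounded, connected, open set with $C^\infty$ boundary and outward unit
normal $\nu$. The refractive index $n\in L^\infty(D)$ may be complex and satisfies
$\Rt n\ge n_0>0$. We call $m:=n-1$ the contrast. The acoustic \emph{interior transmission problem}
asks for $u,v\in L^2(D)$ such that
\begin{equation}\label{itp}
\Delta u+k^2nu=0,\qquad \Delta v+k^2v=0\quad\text{in }D,\qquad u-v\in H_0^2(D).
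\end{equation}
The electromagnetic one asks for $E,E_0\in L^2(D)^3$ such that
\begin{equation}\label{itpm}
\curl\curl E-k^2nE=0,\qquad \curl\curl E_0-k^2E_0=0\quad\text{in }D,\qquad E-E_0\in\cU_0,
\end{equation}
where $\cU_0:=\{W\in H_0(\curl,D):\curl W\in H_0(\curl,D)\}$.
A number $k\in\C\setminus\{0\}$ is a \emph{transmission eigenvalue} if the problem has a
nonzero solution. Its multiplicity is the dimension of the space of solutions.

These problems go back to Kirsch \cite{K86} and to Colton and Monk \cite{CM}. If $k>0$ is not a
transmission eigenvalue, the far-field operator is injective and has dense range, which is the
starting point of the sampling methods \cite{CCH,CK}. Yang, Zhang and Zhang \cite{YZZ} used the
interior transmission problem to prove that one frequency determines a penetrable obstacle,
whatever it contains. They pose the problem in a small domain touching $\pa D$, where it is
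well-posed. When the transmission coefficient equals one, this step requires the contrast to stay
away from zero and to keep one sign in the small domain. For later uniqueness results obtained by
other methods, see for example \cite{Y21,OAI}. The present paper concerns the sign condition.

A condition of this kind appears throughout the theory of \eqref{itp}. For contrasts of one sign
in $D$, discreteness of the transmission eigenvalues was proved in \cite{CKP,RS}, and existence
in \cite{PS,CGH}. Contrasts of one sign which vanish on $\pa D$ are treated in \cite{SS}.
Sylvester \cite{S} showed that discreteness only requires a sign condition near $\pa D$; see
also \cite{K16,NN}, and \cite{BCH,LV} for a contrast in the principal part. Robbiano \cite{R}
proved that there are infinitely many transmission eigenvalues if $n$ is smooth and $n\ne1$ on
$\pa D$. For the Maxwell equations, discreteness is known under conditions which again exclude a
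change of sign of the contrast along the boundary \cite{H,C,HM,CN}.

Much less is known when the sign does change on $\pa D$. Bonnet-Ben Dhia and Chesnel \cite{BC}
showed, for a planar problem with a jump in the principal coefficient, that the Fredholm property
can be lost. Whether the transmission eigenvalues of \eqref{itp} remain discrete is one of the main
open problems of the subject; see \cite{CCH,CCH21}. We answer this question under the following
condition, in which $\Sigma:=\{x\in\pa D:n(x)=1\}$.

\medskip\noindent
{\bf Assumption (T).} The index $n$ is real-valued and Lipschitz continuous in a neighborhood
$\cO$ of $\pa D$ in $\ov D$. There are a smooth real vector field $X_0$ on $\ov D$, tangent to
$\pa D$, and a constant $c>0$ such that $X_0\cdot\nabla n\ge c$ almost everywhere near $\Sigma$.
\medskip

If $n$ is real and $C^1$ near $\pa D$, then (T) says exactly that the tangential gradient of $n$
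does not vanish on $\Sigma$. By Sard's theorem, this holds for an open and dense set of positive
functions in $C^r(\ov D)$, $1\le r\le\infty$. A simple example is $n=1+x_1/2$ in the unit ball.
We prove the following.
\begin{itemize}
\item Under (T), the transmission eigenvalues of \eqref{itp} and of \eqref{itpm} have finite
multiplicity and no finite accumulation point (Theorems \ref{thm:disc} and \ref{thm:discM}).
\item Without (T), the transmission eigenvalues of \eqref{itp} can be dense in $(0,\infty)$, even if
$n$ is smooth and $n\neq1$ almost everywhere (Theorem \ref{thm:dense}).
\item For a generic real $n$ whose contrast changes sign on a component of $\pa D$, the problem
\eqref{itp} has no transmission eigenvalues in the complex plane (Theorem \ref{thm:none}).
\item If (T) holds and $\Sigma\ne\emptyset$, the inhomogeneous version of \eqref{itp} has infinitely
many solvability conditions for every $k$, however small $D$ is (Lemma \ref{lem:coker}). As a
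result, the usual criterion of the linear sampling method fails at every frequency
(Corollary \ref{cor:lsm}).
\end{itemize}
Together with \cite{R}, this gives a dichotomy for generic smooth real acoustic media. There are
infinitely many transmission eigenvalues if the contrast does not vanish on the boundary, and there
are none if it does. We do not treat contrasts which change sign by a jump or have degenerate zeros
on $\pa D$, and the last three statements are proved only in the acoustic case.

The proofs start from an estimate for large imaginary $k$. Away from $\Sigma$ we use a localized
form of the energy argument of \cite{S,K16}, which shows that a solution must concentrate near
$\Sigma$. The new step is to test the equation with a difference quotient of the solution along
the flow of $X_0$. The resulting identity contains $X_0\cdot\nabla n$ in place of the indefinite
weight $n-1$, and it excludes such concentration. This is a virial argument in the sense of
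Mourre's positive commutator method \cite{M}. The transmission eigenvalues then behave like
eigenvalues embedded in a continuous spectrum, which are typically unstable under perturbation
\cite{AHS}. This explains their generic absence.

Section \ref{sec2} treats the acoustic problem and Section \ref{sec3} the electromagnetic one.
Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of
$L^2(D)$. The bracket also denotes dualities which extend this inner product.

\section{The acoustic problem}\label{sec2}

In this section we first write \eqref{itp} as a linear operator pencil and prove an a priori estimate for it.
We then deduce the discreteness and the generic absence of the transmission eigenvalues.

\subsection{The interior transmission problem}

Suppose that (T) holds, and put $N_\delta:=\{x\in D:\dist(x,\Sigma)<\delta\}$.
Multiply $X_0$ by a smooth nonnegative cut-off function which equals one near $\Sigma$. This gives
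a smooth field $X$, tangent to $\pa D$ and supported in $\cO$, such that for some $\delta_0>0$
\begin{equation}\label{X}
X\cdot\nabla m\ge0\ \text{ a.e. in }\supp X,\qquad X\cdot\nabla m\ge c\ \text{ a.e. in }N_{\delta_0}.
\end{equation}
The support of $X$ can be taken as close to $\Sigma$ as we wish. If $\Sigma=\emptyset$, we take $X=0$.

Put $\tau:=-k^2$. As in \cite{S}, the substitution $W=(u-v)/\tau$ turns \eqref{itp} into the case
$f=g=0$ of the system
\begin{equation}\label{sys}
(-\Delta+\tau n)W+mv=f,\qquad(-\Delta+\tau)v=g,\qquad (W,v)\in H_0^2(D)\times L^2(D).
\end{equation}
For any solution of \eqref{sys} we write $u:=v+\tau W$ and $P:=-\Delta+\tau$. Then
\begin{equation}\label{sys2}
PW=f-mu,\qquad(-\Delta+\tau n)u=g+\tau f.
\end{equation}

We require one derivative of $f$, in the direction of $X$. Let
\[
Y:=\{f\in L^2(D):X\cdot\nabla f\in L^2(D)\},\qquad \cY:=Y\times H^{-1}(D),
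\]
with their natural norms, and denote the pair of left-hand sides in \eqref{sys} by $T_\tau(W,v)$. Then
\[
T_\tau=T_0+\tau B,\qquad B(W,v):=(nW,v).
\]
Since $n$ is Lipschitz near $\supp X$, the operator $B$ is compact from $H_0^2(D)\times L^2(D)$
into $\cY$. Let $\cX$ be the space of those $(W,v)\in H_0^2(D)\times L^2(D)$ for which
$T_0(W,v)\in\cY$. It is a Banach space with the graph norm. Every solution of \eqref{sys} with
$(f,g)\in\cY$ belongs to $\cX$.

The operators $T_\tau:\cX\to\cY$ need not be Fredholm. The following lemma replaces the analytic
Fredholm theorem.

\begin{lemma}\label{lem:pencil}
Let $\cX,\cY$ be complex Banach spaces, and let $T_\tau=T_0+\tau B:\cX\to\cY$ be bounded, with $B$
compact. Suppose that $\|x\|\le C\|T_{\tau_*}x\|$ for some $\tau_*\in\C$ and all $x\in\cX$.

{\rm(i)} Every $T_\tau$ has closed range and finite-dimensional kernel. The eigenvalues, that is,
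the numbers $\tau$ with $\ker T_\tau\ne\{0\}$, have no finite accumulation point.

{\rm(ii)} For each eigenvalue $\tau_0$ there is a finite-dimensional subspace $\cN\subset\cX$ such
that $T_\tau\cN\subset B\cN$ for all $\tau$, and $T_{\tau_0}x\in B\cN$ only if $x\in\cN$.
\end{lemma}

\begin{proof}
The first assertion holds for any compact perturbation of an operator which is bounded below.
Let $\mathcal G$ be the set of $x_0\in\cX$ for which there are $x_1,x_2,\ldots$ with
$T_{\tau_*}x_{j+1}=Bx_j$ for all $j\ge0$. The $x_j$ are unique and $\|x_{j+1}\|\le C\|Bx_j\|$.
Hence $\mathcal G$ is a closed subspace, and $S:x_0\mapsto x_1$ is a compact operator on
$\mathcal G$. For $\tau\ne\tau_*$ we have $T_\tau x=0$ if and only if $x\in\mathcal G$ and
$Sx=(\tau_*-\tau)^{-1}x$. So (i) follows from the Riesz--Schauder theory.

For (ii), put $s:=(\tau_*-\tau_0)^{-1}$ and let $\cN$ be the generalized eigenspace of $S$ at $s$.
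Since $S\cN=\cN$, we have $T_{\tau_*}\cN=B\cN$, and so $T_\tau\cN\subset B\cN$.
If $T_{\tau_0}x=By$ with $y\in\cN$, then $Bx=T_{\tau_*}(sx-sSy)$. Thus $B$ maps $\C x+\cN$ into
$T_{\tau_*}(\C x+\cN)$. It follows that $x\in\mathcal G$ and $(S-s)x=-sSy\in\cN$, whence $x\in\cN$.
\end{proof}

\subsection{A priori estimates for large imaginary wave numbers}

\begin{theorem}\label{thm:est}
Assume {\rm(T)}. For every sufficiently large $\tau>0$ there is a constant $C_\tau$ such that all
solutions of \eqref{sys} with $(f,g)\in\cY$ satisfy
\begin{equation}\label{est}
\|W\|_{H^2(D)}+\|v\|\le C_\tau\|(f,g)\|_{\cY}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\tau\ge1$ and $F:=\|(f,g)\|_{\cY}$. Constants denoted by $C$ are independent of $\tau$ and of
the solution. We use two symbols for error terms. The symbol $\cR$ stands for any quantity bounded in
modulus by $C_\tau F(\|u\|+F)$. The symbol $\cE$ stands for any quantity bounded in modulus by
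$C\tau^{-1/2}\|u\|^2+|\cR|$, where the constants may depend on the cut-off function in use.

Extend $W$ by zero to $\R^3$. Plancherel's theorem and \eqref{sys2} give
\begin{equation}\label{basic}
\|W\|_{H^2(D)}+\tau^{1/2}\|\nabla W\|+\tau\|W\|\le C(\|mu\|+F),\qquad \|v\|\le C(\|u\|+F).
\end{equation}
It therefore suffices to prove that $\|u\|^2\le|\cR|$. Since $C_c^\infty(D)$ is dense in $H^2_0(D)$,
\begin{equation}\label{dual}
\langle PW',v\rangle=\langle W',g\rangle\qquad\text{for all }W'\in H_0^2(D).
\end{equation}

\emph{Step 1. The interior.} Let $\chi\in C_c^\infty(D)$ be real. By elliptic regularity,
$u\in H^1_{\rm loc}(D)$. Testing the second equation in \eqref{sys2} with $\chi^2u$, we find
\[
\|\nabla(\chi u)\|^2+\tau n_0\|\chi u\|^2\le\|u\nabla\chi\|^2+C_\tau F\|\chi u\|_{H^1(D)}.
\]
Hence $\|\chi u\|^2=\cE$.

\emph{Step 2. The boundary away from $\Sigma$.} Let $\chi\in C^\infty(\ov D)$ be nonnegative and
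supported in $\cO$. The commutator $[P,\chi]$ is of first order and independent of $\tau$.
So \eqref{dual} with $W'=\chi W$, together with \eqref{basic}, gives
\begin{equation}\label{e1}
\langle PW,\chi v\rangle=\langle\chi W,g\rangle-\langle[P,\chi]W,v\rangle=\cE.
\end{equation}
Also, $\tau\|\nabla W\|\|W\|=\cE$ by \eqref{basic}. An integration by parts then shows that, for
$a=1$ and for $a=n$,
\begin{equation}\label{e2}
\tau\Rt\langle(-\Delta+\tau a)W,\chi W\rangle=\tau\int_D\chi\big(|\nabla W|^2+\tau a|W|^2\big)dx+\cE.
\end{equation}

Suppose that $m>0$ on $\supp\chi$. Test $PW=f-mu$ with $\chi u=\chi v+\tau\chi W$. By
\eqref{e1} and \eqref{e2},
\[
\int_D\chi m|u|^2dx+\tau\int_D\chi\big(|\nabla W|^2+\tau|W|^2\big)dx=\cE.
\]
Suppose instead that $m<0$ on $\supp\chi$. By \eqref{e1},
\[
\cE=\Rt\langle mu,\chi v\rangle=\int_D\chi m|v|^2dx+\tau\Rt\langle\chi W,mv\rangle.
\]
Insert $mv=f-(-\Delta+\tau n)W$ in the last term and use \eqref{e2}. This gives
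\[
\int_D\chi|m||v|^2dx+\tau\int_D\chi\big(|\nabla W|^2+\tau n|W|^2\big)dx=\cE.
\]
In both cases $\int_D\chi|u|^2dx=\cE$.

For $0<\delta\le\delta_0$, the closure of $D\setminus N_\delta$ is covered by finitely many open sets on each
of which Step 1 or one of these two cases applies. Moreover, $|m|\le C\delta$ in $N_\delta$ for small $\delta$. Hence
\begin{equation}\label{conc}
\|u\|^2_{L^2(D\setminus N_\delta)}\le C_\delta\tau^{-1/2}\|u\|^2+|\cR|,\qquad
\|mu\|^2\le\big(C\delta^2+C_\delta\tau^{-1/2}\big)\|u\|^2+|\cR|.
\end{equation}

\emph{Step 3. The virial estimate.} We claim that
\begin{equation}\label{virial}
\int_{\supp X}(X\cdot\nabla m)|u|^2dx\le C\|mu\|\|u\|+|\cR|,
\end{equation}
with $C$ independent of $\tau$ and $\delta$. As $X$ is tangent to $\pa D$, its flow $\phi_s$
consists of diffeomorphisms of $\ov D$. They preserve $\supp X$ and fix all other points. Put
\[
U_sh:=h\circ\phi_s,\qquad Q_s:=\frac{U_s-U_{-s}}{2s}.
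\]
The $L^2$ adjoint of $U_s$ is $U_s^*=J_{-s}U_{-s}$, where the Jacobian satisfies $J_s=1+O(s)$ in
$C^2(\ov D)$. Test $PW=f-mu$ with $Q_su$:
\begin{equation}\label{four}
\Rt\langle mu,Q_su\rangle=\Rt\langle f,Q_su\rangle-\Rt\langle PW,Q_sv\rangle-\tau\Rt\langle PW,Q_sW\rangle.
\end{equation}
We examine the four terms in turn as $s\to0$.

(a) Since $m$ is real on $\supp X$ and $U_{-s}^*(mu)=J_s(m\circ\phi_s)U_su$,
\[
\Rt\langle mu,Q_su\rangle=\Rt\int_{\supp X}\frac{m-m\circ\phi_s}{2s}\,u\,\ov{U_su}\,dx+O(\|mu\|\|u\|).
\]
Here $(m\circ\phi_s-m)/s$ is bounded and converges to $X\cdot\nabla m$ in measure, and $U_su\to u$
in $L^2(D)$. So the integral converges to $-\frac12\int_{\supp X}(X\cdot\nabla m)|u|^2dx$.

(b) For $f\in Y$ we have $U_sf-f=\int_0^sU_t(X\cdot\nabla f)\,dt$, as one sees by pairing with test
functions. Thus $\|Q_s^*f\|\le CF$, and $\langle f,Q_su\rangle=\cR$ uniformly in $s$.

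(c) The operator $U_s^*$ preserves $H_0^2(D)$. The commutator $[U_s^*,P]=-[U_s^*,\Delta]$ is
independent of $\tau$ and has norm $O(s)$ from $H^2(D)$ to $L^2(D)$. By \eqref{dual},
\[
\langle PW,Q_sv\rangle=\langle Q_s^*W,g\rangle+O(\|W\|_{H^2(D)}\|v\|).
\]
Since $\|Q_s^*W\|_{H^1(D)}\le C\|W\|_{H^2(D)}$, the estimate \eqref{basic} bounds this term by
$C\|mu\|\|u\|+|\cR|$.

(d) Let $\mathfrak a(W,W'):=\langle\nabla W,\nabla W'\rangle+\tau\langle W,W'\rangle$.
A change of variables gives
\[
\mathfrak a(W,U_sW)=\mathfrak a(U_{-s}W,W)+O(s)\,\mathfrak a(W,W),
\]
uniformly in $\tau$. The form $\mathfrak a$ is Hermitian, so
$|\Rt\langle PW,Q_sW\rangle|\le C\mathfrak a(W,W)$. By \eqref{basic},
$\tau\mathfrak a(W,W)\le C\|mu\|\|u\|+|\cR|$.

Letting $s\to0$ in \eqref{four} proves \eqref{virial}.

\emph{Step 4. Conclusion.} By \eqref{X} and \eqref{virial},
\[
\|u\|^2_{L^2(N_\delta)}\le\tfrac12\|u\|^2+C\|mu\|^2+|\cR|.
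\]
Together with \eqref{conc}, this gives
\[
\|u\|^2\le\big(\tfrac12+C\delta^2+C_\delta\tau^{-1/2}\big)\|u\|^2+|\cR|.
\]
Choose first $\delta$ small and then $\tau$ large, so that the factor in parentheses is at most $3/4$.
Then $\|u\|\le C_\tau F$, and \eqref{est} follows from \eqref{basic}.
\end{proof}

\begin{remark}\label{rem:unif}{\rm
Let $n\in C^1(\ov D)$ be real and satisfy (T). The same field $X$, the same $\delta$ and the same finitely
many cut-off functions serve for all real indices which are close enough to $n$ in $C^1(\ov D)$.
So \eqref{est} holds for all of them with the same $\tau$ and $C_\tau$.}
\end{remark}

\subsection{Discreteness of the transmission eigenvalues}

\begin{theorem}\label{thm:disc}
Assume {\rm(T)}. Then the transmission eigenvalues of \eqref{itp} have finite multiplicity and no
accumulation point in $\C$.
\end{theorem}

\begin{proof}
Fix $\tau_*$ for which \eqref{est} holds. Since $T_0=T_{\tau_*}-\tau_*B$, the estimate \eqref{est}
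also controls the graph norm, so $T_{\tau_*}:\cX\to\cY$ is bounded below. A nonzero solution of
\eqref{itp} corresponds to a nonzero element of $\ker T_{-k^2}$. Now apply Lemma \ref{lem:pencil}(i).
\end{proof}

The proof is valid in any dimension $d\ge2$. The next result shows that smoothness of $n$
cannot replace Assumption (T).

\begin{theorem}\label{thm:dense}
Let $D$ be the unit ball and let $k_1,k_2,\ldots$ be any positive numbers. There is a real radial
function $n\in C^\infty(\ov D)$, with $0<|n-1|\le1/2$ almost everywhere, for which every $k_j$ is a
transmission eigenvalue of \eqref{itp}.
\end{theorem}

\begin{proof}
Let $m(r)$ be continuous with $|m|\le1/2$. For a spherical harmonic $Y_l$ of degree $l$, the
function $r^lA(r)Y_l$ solves $\Delta u+k^2nu=0$ if
\[
A(r)=1-k^2\int_0^rs^{-2l-2}\int_0^st^{2l+2}n(t)A(t)\,dt\,ds.
\]
The integral operator has norm at most $k^2/(2l+3)$ on $C[0,1]$. If $l$ is large in terms of $k$,
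there is thus a solution with $1/2\le A\le2$, and it depends continuously on $m$.
Let $A_0$ be the solution for $m=0$. The Wronskian of $r^lA$ and $r^lA_0$ at $r=1$ equals
$-k^2I$, where
\[
I:=\int_0^1m\,A\,A_0\,r^{2l+2}dr.
\]
If $I=0$, the two solutions have proportional Cauchy data on $\pa D$, so $k$ is a transmission
eigenvalue.

Put $\rho_i:=1-2^{-i}$. Take smooth functions $b_j^+$ and $b_j^-$ on $\R$ which are positive on
$(\rho_{2j-2},\rho_{2j-1})$ and $(\rho_{2j-1},\rho_{2j})$, respectively, and vanish elsewhere.
We seek $m$ in the form
\[
m=\sum_{j\ge1}(\varepsilon_jb_j^+-t_jb_j^-),\qquad 0<t_j\le\varepsilon_j\le1.
\]
Write $\mu_j(b):=\int_0^1b\,r^{2l_j+2}dr$ and $\gamma_j:=\varepsilon_j\mu_j(b_j^+)$.
We choose $\varepsilon_1,l_1,\varepsilon_2,l_2,\ldots$ successively. First take $\varepsilon_j$ so
small that
\[
\varepsilon_j\|b_j^\pm\|_{C^j}\le2^{-j},\qquad
\varepsilon_j\mu_i(b_j^++b_j^-)\le2^{-j}\gamma_i/100\quad\text{for }i<j.
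\]
Then take $l_j$ so large that $1/2\le A\le2$ for $k=k_j$ and all admissible $m$, and that
\[
\sum_{i<j}\mu_j(b_i^++b_i^-)\le\gamma_j/100,\qquad
\theta_j:=\gamma_j/\mu_j(b_j^-)\le\varepsilon_j/100.
\]
This is possible because the earlier bumps lie to the left of $b_j^+$ and $b_j^-$ lies to its right.

For $t$ in the product of the intervals $[\theta_j/100,100\theta_j]$, the contrast $m$ is smooth
and $0<|m|\le1/2$ almost everywhere. Let $I_j(t)$ be the value of $I$ for $k=k_j$ and $l=l_j$.
It is continuous in the product topology. Since $1/4\le AA_0\le4$, we have
\[
I_j\ge\Big(\frac14-\frac{12}{100}\Big)\gamma_j>0\ \text{ if }t_j=\frac{\theta_j}{100},\qquad
I_j\le\Big(4+\frac8{100}-25\Big)\gamma_j<0\ \text{ if }t_j=100\theta_j.
\]
Consider the map which sends each $t_j$ to the point of $[\theta_j/100,100\theta_j]$ nearest to
$t_j+I_j(t)$. By the Schauder--Tychonoff theorem it has a fixed point. The two inequalities
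exclude the endpoints, so $I_j=0$ for all $j$ at the fixed point.
\end{proof}

\subsection{Absence of transmission eigenvalues}

We now show that a change of sign makes the interior transmission problem overdetermined.

\begin{lemma}\label{lem:coker}
Assume {\rm(T)} and $\Sigma\ne\emptyset$. For every $\tau\in\C$, the functions $f\in C_c^\infty(D)$
for which \eqref{sys} is solvable with $g=0$ form a subspace of infinite codimension in $C_c^\infty(D)$.
\end{lemma}

\begin{proof}
Suppose that the codimension is finite. Let $Y_0$ be the closure of $C_c^\infty(D)$ in $Y$.
The range of $T_\tau$ is closed, so $Y_1:=\{f\in Y_0:(f,0)\in T_\tau\cX\}$ is closed and has finite
codimension in $Y_0$. By the open mapping theorem, each $f\in Y_1$ has a solution with
\begin{equation}\label{om}
\|W\|_{H^2(D)}+\|v\|\le C\|f\|_Y.
\end{equation}

Let $x_0\in\Sigma$. By \eqref{X}, $X(x_0)\ne0$. Since $X$ is tangent to $\pa D$, there are smooth coordinates
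$y=(y_1,y_2,y_3)$ centered at $x_0$ in which $D=\{y_3>0\}$ and $X=\pa/\pa y_1$.
On $y_3=0$, let $\kappa(y_1,y_2)$ be the root with positive real part of
\[
(i\nabla y_2-\kappa\nabla y_3)\cdot(i\nabla y_2-\kappa\nabla y_3)=0.
\]
Take $b\in C_c^\infty(\R)$ with small support and equal to one on an interval $[-r,r]$. Take a
nonzero $a\in C_c^\infty((-r,r)^2)$ with $a\ge0$, and $\psi\in C_c^\infty(0,\infty)$ with
$\int\psi(t)e^{-\ov{\kappa(0)}t}dt\ne0$. For small $\delta>0$ and large $\eta$, put
\begin{align*}
f_\eta&:=\eta^{1/2}\delta^{-1/2}\,b(y_1)\,b(y_2/\delta)\,\psi(\eta y_3)\,e^{i\eta y_2},\\
h_\eta&:=\eta^{1/2}\,a(y_1/\delta,y_2/\delta)\,b(y_3)\,e^{\eta(iy_2-\kappa y_3)}.
\end{align*}
Then $f_\eta\in C_c^\infty(D)$, and $\|f_\eta\|_Y\le C$ independently of $\delta$ and $\eta$.

Fix $\delta$ and let $\eta\to\infty$. The measure of $\supp f_\eta$ tends to zero, so $f_\eta\to0$
weakly in $Y_0$. Hence there are $f_\eta'\in Y_1$ with $\|f_\eta-f_\eta'\|_Y\to0$. Let
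$(W_\eta,v_\eta)$ be corresponding solutions satisfying \eqref{om}. By the choice of $\kappa$,
\[
|\Delta h_\eta|\le C_\delta\,\eta^{1/2}(\eta+\eta^2y_3)e^{-c_1\eta y_3}
\]
for some $c_1>0$. Thus $y_3^2\Delta h_\eta$ and $y_3^2h_\eta$ tend to zero in $L^2(D)$. By Hardy's inequality
in $H_0^2(D)$, the functions $y_3^{-2}W_\eta$ are bounded in $L^2$ near $x_0$. It follows that
$\langle(-\Delta+\tau n)W_\eta,h_\eta\rangle\to0$. The first equation in \eqref{sys} now gives
\[
\langle f_\eta,h_\eta\rangle=\langle mv_\eta,h_\eta\rangle+o(1).
\]
For small $\delta$, the left-hand side converges to a number of modulus at least $c_2\delta^{3/2}$,
where $c_2>0$ is independent of $\delta$. On the other hand, $\|h_\eta\|\le C\delta$, and
$|m|\le C(\delta+y_3)$ on $\supp h_\eta$. So the upper limit of the modulus of the right-hand side
is at most $C\delta^2$. This is a contradiction when $\delta$ is small.
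\end{proof}

We need a description of the solvability conditions. Let $\mathcal L_\tau$ be the space of bounded linear
functionals on $\cY$ which vanish on $T_\tau\cX$. For $\ell\in\mathcal L_\tau$ and test functions
$f,g$, write
\[
\ell(f,g)=\int_D(u'f+W'g)\,dx.
\]
Here $W'\in H_0^1(D)$, and $u'=a_1-\dive(a_2X)$ with $a_1,a_2\in L^2(D)$. Applying $\ell$ to
$T_\tau(W,v)$ with $W,v\in C_c^\infty(D)$, we obtain
\begin{equation}\label{adj}
(-\Delta+\tau n)u'=0,\qquad(-\Delta+\tau)W'+mu'=0\quad\text{in }D.
\end{equation}
The products make sense because $n$ is Lipschitz near $\supp X$. By elliptic regularity,
$u'\in H^2_{\rm loc}(D)$, so $u'$ is continuous. Under the hypotheses of Lemma \ref{lem:coker}, the
functions $u'$ span an infinite-dimensional space, since $T_\tau\cX$ is the common kernel of
the functionals in $\mathcal L_\tau$.

\begin{theorem}\label{thm:none}
Let $1\le r\le\infty$. Let $\mathcal M$ be the open set of positive functions $n\in C^r(\ov D)$ for which
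$n-1$ takes both signs on some connected component of $\pa D$. Then, for all $n$ in a countable intersection
of open dense subsets of $\mathcal M$, the problem \eqref{itp} has no transmission eigenvalues in
$\C\setminus\{0\}$.
\end{theorem}

\begin{proof}
The indices which satisfy (T) form an open dense subset of $\mathcal M$, and $\Sigma\ne\emptyset$ for
each of them. Let $\mathcal M_R$ consist of those for which $T_\tau$ is injective whenever $|\tau|\le R$.
It suffices to show that $\mathcal M_R$ is open and dense for every integer $R$.

\emph{Step 1. Openness.} Let $n$ satisfy (T), and let $n_j\to n$ with $n_j\notin\mathcal M_R$.
For large $j$ there are $|\tau_j|\le R$ and solutions $(W_j,v_j)$ of the homogeneous system \eqref{sys} for
$(n_j,\tau_j)$ with $\|W_j\|_{H^2(D)}+\|v_j\|=1$. Apply Theorem \ref{thm:est} and
Remark \ref{rem:unif} at a fixed large $\tau_*$, with the right-hand side
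$(\tau_*-\tau_j)(n_jW_j,v_j)$. This gives
\[
1\le C\big(\|W_j\|_{H^1(D)}+\|v_j\|_{H^{-1}(D)}\big).
\]
By compactness, a subsequence has a nonzero weak limit. It solves the homogeneous system for $n$ and
some $|\tau|\le R$. So $n\notin\mathcal M_R$.

\emph{Step 2. Choice of a perturbation.} Let $n\in\mathcal M$ satisfy (T), and fix a ball $G\Subset D$ whose
closure does not meet $\supp X$. Let $\tau_0$ be an eigenvalue of the pencil, and let $\cN$ be as in
Lemma \ref{lem:pencil}(ii). The functionals in $\mathcal L_{\tau_0}$ which vanish on $B\cN$ form a
subspace $\mathcal L'$ of finite codimension. So their functions $u'$ still span an
infinite-dimensional space.

Take a basis $(W_i,v_i)$, $1\le i\le p$, of $\ker T_{\tau_0}$ and put $u_i:=v_i+\tau_0W_i$.
These functions are linearly independent. Indeed, if $u=0$ for an element of the kernel, then
$(-\Delta+\tau_0)W=0$ with $W\in H_0^2(D)$, so $W=0$ and $v=0$. Take also linearly independent
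functions $u_1',\ldots,u_p'$ coming from $\mathcal L'$.

By unique continuation, both families are linearly independent on every nonempty open subset of $D$. Choosing
points one after another, we see that $\det[u_i(x_j)]$ and $\det[u_i'(x_j)]$ are both nonzero on a dense
open set of tuples $(x_1,\ldots,x_p)\in G^p$. If a real function $\varphi\in C_c^\infty(G)$
approximates the sum of the Dirac masses at such a tuple, then
\begin{equation}\label{det}
\det\Big[\int_D\varphi\,u_iu_j'\,dx\Big]\ne0.
\end{equation}
This determinant is a polynomial in $\varphi$, and there are only finitely many eigenvalues with
$|\tau_0|\le R$. So one real $\varphi\in C_c^\infty(G)$ satisfies \eqref{det} for all of them.

\emph{Step 3. Density.} We claim that $n+t\varphi\in\mathcal M_R$ for all small $t\ne0$.
The pencil for $n+t\varphi$ acts between the same spaces and equals $T_\tau+tV_\tau$, where
$V_\tau(W,v):=(\varphi(v+\tau W),0)$. If the claim is false, there are nonzero $t_j\to0$, numbers
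$\tau_j\to\tau_0$ with $|\tau_0|\le R$, and unit vectors $x_j\in\cX$ such that
\begin{equation}\label{pert}
T_{\tau_j}x_j=-t_jV_{\tau_j}x_j.
\end{equation}
Then $T_{\tau_0}x_j\to0$. By Lemma \ref{lem:pencil}(i), a subsequence converges to a unit vector
$x\in\ker T_{\tau_0}$.

By Lemma \ref{lem:pencil}(ii), $T_\tau$ induces an operator from $\cX/\cN$ to $\cY/B\cN$. At $\tau_0$
this operator is injective and has closed range, so it is uniformly bounded below for $\tau$ near
$\tau_0$. Thus \eqref{pert} implies $\dist(x_j,\cN)=O(t_j)$. For $\ell\in\mathcal L'$ we therefore have
$\ell(Bx_j)=O(t_j)$, and \eqref{pert} gives
\[
-t_j\,\ell(V_{\tau_j}x_j)=(\tau_j-\tau_0)\,\ell(Bx_j)=o(t_j).
\]
Hence $\ell(V_{\tau_0}x)=0$ for all $\ell\in\mathcal L'$. This means that $\int_D\varphi uu_i'\,dx=0$ for
$1\le i\le p$, where $u$ is a nontrivial combination of $u_1,\ldots,u_p$. This contradicts \eqref{det}.
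\end{proof}

We end this section with a consequence for the inverse problem. Let $k>0$, extend $n$ by one outside
$D$, and let $u^\infty(\widehat x;d)$ be the far-field pattern for the incident wave $e^{ikx\cdot d}$.
The far-field operator and the Herglotz wave with density $h\in L^2(\mathbb S^2)$ are
\[
(\mathcal Fh)(\widehat x):=\int_{\mathbb S^2}u^\infty(\widehat x;d)h(d)\,ds(d),\qquad
v_h(x):=\int_{\mathbb S^2}e^{ikx\cdot d}h(d)\,ds(d).
\]
For the media of Theorem \ref{thm:none}, $\mathcal F$ is injective with dense range at \emph{every}
frequency; see \cite[Chapter 8]{CK}. Let $\Phi_z(x):=e^{ik|x-z|}/(4\pi|x-z|)$, with far-field pattern
$\Phi_z^\infty$. The linear sampling method recognizes points $z\in D$ by the existence of densities
$h_j$ such that $\mathcal Fh_j\to\Phi_z^\infty$ and $v_{h_j}$ stays bounded in $L^2(D)$ \cite{CCH}.
A change of sign destroys this criterion.

\begin{corollary}\label{cor:lsm}
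Assume {\rm(T)}, $\Sigma\ne\emptyset$ and $\operatorname{Im}n\ge0$, and let $\R^3\setminus\ov D$ be connected.
For every $k>0$ and almost every $z\in D$, the convergence $\mathcal Fh_j\to\Phi_z^\infty$ in
$L^2(\mathbb S^2)$ implies $\|v_{h_j}\|\to\infty$.
\end{corollary}

\begin{proof}
Let $\tau=-k^2$. For $\ell\in\mathcal L_\tau$, the function $v':=u'-\tau W'$ solves the Helmholtz
equation in $D$, by \eqref{adj}. If $v'=0$, then $u'\in H_0^1(D)$, and this confines $u'$ to a
finite-dimensional space. So we can choose $\ell$ with $v'\ne0$. The zeros of the analytic function
$v'$ form a null set.

Suppose that $\mathcal Fh_j\to\Phi_z^\infty$ and that a subsequence of $v_{h_j}$ converges weakly to
$v$ in $L^2(D)$. The scattered field $u^s\in H^2_{\rm loc}(\R^3)$ generated by $v$ has far-field
pattern $\Phi_z^\infty$. By Rellich's lemma, $u^s=\Phi_z$ outside $D$. Take $\chi\in C^\infty(\ov D)$ equal to one
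near $\pa D$ and to zero near $z$, and put
\[
W:=(u^s-\chi\Phi_z)/\tau\in H_0^2(D),\qquad g:=(-\Delta+\tau)(\chi\Phi_z)\in C_c^\infty(D).
\]
Since $(-\Delta+\tau n)(v+u^s)=0$ in $D$, we find from \eqref{sys2} that
$T_\tau(W,v+\chi\Phi_z)=(-g/\tau,g)$. Applying $\ell$ gives $\int_Dv'g\,dx=0$. By Green's formula this
integral equals $v'(z)$. So $z$ lies in the null set above.
\end{proof}

\section{The electromagnetic problem}\label{sec3}

In this section we prove discreteness for \eqref{itpm} by the method of Section \ref{sec2}.
Two changes are needed. Curl-free fields must be separated off to obtain a compact pencil,
and the space $\cU_0$ is not invariant under multiplication by cut-off functions.

\subsection{The interior transmission problem}

If $W\in\cU_0$ is extended by zero, then $\curl W$ is divergence-free in $\R^3$ and has its curl in
$L^2(\R^3)^3$. Hence
\[
\cU_0=\{W\in H_0(\curl,D):\curl W\in H_0^1(D)^3\},
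\]
and we give this space the norm $\|W\|+\|\curl W\|_{H^1(D)}$. Test fields are dense in $\cU_0$.
To see this, pull back the zero extension of $W$, as a one-form, by the flow of a smooth field transversal to
$\pa D$. This moves its support into $D$, and one can then mollify.

Let $K:=\{W\in H_0(\curl,D):\curl W=0\}\subset\cU_0$, and let $\Pi$ be the orthogonal projection of
$L^2(D)^3$ onto $K^\perp$. Fields in $K^\perp$ are divergence-free. We use the following standard
estimates for smooth domains \cite{ABDG}, valid for $W\in H_0(\curl,D)$ whenever the right-hand sides are finite:
\begin{gather}
\|W\|_{H^1(D)}\le C(\|W\|+\|\curl W\|+\|\dive W\|),\label{gaffney}\\
\|\Pi W\|_{H^1(D)}\le C\|\curl W\|,\qquad\|\Pi W\|_{H^2(D)}\le C\|\curl W\|_{H^1(D)}.\label{Pi}
\end{gather}
Let $Z:=H_0(\curl,D)\cap K^\perp$ with the norm $\|\curl\cdot\|$, and let $Z^*$ be its antidual.
By \eqref{Pi}, $K^\perp$ is compactly embedded in $Z^*$.

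Assume (T). Fix a collar $\cO_d:=\{x\in D:\dist(x,\pa D)<d\}$ with smooth boundary and closure in
$\cO$. Choose $X$ as in \eqref{X}, with $D\cap\supp X\subset\cO_{d/2}$. We now set
\[
Y:=\{f\in L^2(D)^3:f\in H^1(\cO_d)^3\},\qquad\cY:=Y\times Z^*.
\]
Let $\cX$ consist of the pairs $(W,v)\in\cU_0\times K^\perp$ with the following two properties:
\begin{itemize}
\item $f_0:=\curl\curl W+n(I-\Pi)W+mv$ belongs to $Y$;
\item there is $g_0\in Z^*$ with $\langle\curl\curl W',v\rangle=\langle\Pi W',g_0\rangle$ for all $W'\in\cU_0$.
\end{itemize}
The functional $g_0$ is unique, since $\Pi\cU_0$ is dense in $Z$. Define
\[
T_0(W,v):=(f_0,g_0),\qquad B(W,v):=(n\Pi W,v),\qquad T_\tau:=T_0+\tau B,
\]
and give $\cX$ the graph norm of $T_0$. Then $\cX$ is a Banach space. By \eqref{Pi}, $B$ is compact from
$\cU_0\times K^\perp$ into $\cY$.

\begin{lemma}\label{lem:red}
If $\tau=-k^2\ne0$, the space of solutions of \eqref{itpm} is mapped linearly and injectively into
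$\ker T_\tau$.
\end{lemma}

\begin{proof}
Let $(E,E_0)$ be a solution, and put $w:=E-E_0$ and $v:=E_0$. By density,
$\langle\curl\curl W',v\rangle=\langle W',-\tau v\rangle$ for all $W'\in\cU_0$. Taking $W'\in K$ shows that
$v\in K^\perp$, and then $g_0=-\tau v$. Next, $\curl\curl w+\tau(nw+mv)=0$. So
$W:=\tau^{-1}\Pi w+(I-\Pi)w$ satisfies $f_0=-\tau n\Pi W$. Thus $(W,v)\in\ker T_\tau$, and this pair
determines $(E,E_0)$.
\end{proof}

\subsection{A priori estimates for large imaginary wave numbers}

\begin{theorem}\label{thm:estM}
Assume {\rm(T)}. For every sufficiently large $\tau>0$, the operator $T_\tau:\cX\to\cY$ is bounded below.
\end{theorem}

\begin{proof}
Let $\tau\ge1$, $T_\tau(W_1,v)=(f,g)$ and $F:=\|(f,g)\|_{\cY}$. Put
\[
W:=\Pi W_1+\tau^{-1}(I-\Pi)W_1,\qquad u:=v+\tau W,\qquad h:=\curl W,\qquad P:=\curl\curl+\tau.
\]
Then
\begin{equation}\label{sysM}
PW=f-mu,\qquad\langle PW',v\rangle=\langle\Pi W',g\rangle\quad\text{for all }W'\in\cU_0,
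\end{equation}
and $|\langle\Pi W',g\rangle|\le F\|\curl W'\|$. We use the symbols $\cR$ and $\cE$ as in the proof of
Theorem \ref{thm:est}. Extend $W$ by zero and split its Fourier transform into longitudinal and
transversal parts. This gives
\begin{equation}\label{basicM}
\|h\|_{H^1(D)}+\tau^{1/2}\|h\|+\tau\|W\|\le C(\|mu\|+F),\qquad\|v\|\le C(\|u\|+F).
\end{equation}
So it again suffices to prove that $\|u\|^2\le|\cR|$.

\emph{Step 1. The interior.} By \eqref{sysM}, $\curl\curl u+\tau nu=g+\tau f$ in $D$, where $g$ acts on test fields
through $\Pi$. In particular, $\curl\curl u\in H^{-1}$. Since $\curl u$ is divergence-free, it is locally squareintegrable. Testing with $\chi^2u$, where $\chi\in C_c^\infty(D)$ is real, gives
\[
\|\curl(\chi u)\|^2+\tau n_0\|\chi u\|^2\le\|\nabla\chi\times u\|^2+C_\tau F\big(\|\curl(\chi u)\|+\|u\|\big).
\]
Hence $\|\chi u\|^2=\cE$.

\emph{Step 2. The boundary away from $\Sigma$.} The first equation in \eqref{sysM} reads
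$\curl h+nu-v=f$. Since $\dive v=0$ and $n$ is Lipschitz in $\cO_d$,
\[
\tau\dive W=\dive u=(\dive f-\nabla n\cdot u)/n\quad\text{in }\cO_d.
\]
Take $\theta\in C^\infty(\ov D)$ equal to one in $\cO_{d/2}$ and to zero in $D\setminus\cO_d$.
By \eqref{gaffney} and \eqref{basicM},
\[
\|\theta W\|_{H^1(D)}+\tau^{1/2}\|\theta W\|\le C\tau^{-1/2}(\|u\|+F).
\]
Apply the trace and inverse trace theorems on the dilated domain $\tau^{1/2}D$, where their constants are
uniform in $\tau\ge1$. We obtain $p\in H^2(D)$ with $p=0$ and $\pa_\nu p=W\cdot\nu$ on $\pa D$, and
\[
\|p\|_{H^2(D)}+\tau\|p\|\le C\tau^{-1/2}(\|u\|+F).
\]
The tangential trace of $W$ vanishes, so $W_0:=\theta W-\nabla p$ belongs to $H_0^1(D)^3$.

Let $\chi\in C^\infty(\ov D)$ be nonnegative and vanish in $D\setminus\cO_{d/2}$. Put $W':=\chi W+p\nabla\chi$. Then
\[
\curl W'=\chi h+\nabla\chi\times W_0\in H_0^1(D)^3,
\]
so $W'\in\cU_0$. Moreover,
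\[
PW'-\chi PW=\nabla\chi\times h+\curl(\nabla\chi\times W_0)+\tau p\nabla\chi,
\]
and the right-hand side has norm at most $C\tau^{-1/2}(\|u\|+F)$. By \eqref{sysM},
\[
\langle PW,\chi v\rangle=\cE.
\]
Since $\tau\|h\|\|W\|=\cE$, an integration by parts also gives, for $a=1$ and for $a=n$,
\[
\tau\Rt\langle\curl\curl W+\tau aW,\chi W\rangle=\tau\int_D\chi\big(|h|^2+\tau a|W|^2\big)dx+\cE.
\]
These are \eqref{e1} and \eqref{e2}, with $\curl\curl$ in place of $-\Delta$ and $h$ in place of $\nabla W$.
The rest of Step 2 in the proof of Theorem \ref{thm:est} uses only these two relations,
$PW=f-mu$ and $u=v+\tau W$. Hence \eqref{conc} holds.

\emph{Step 3. The virial estimate.} We let the flow act on fields as on one-forms:
\[
U_sW:=(D\phi_s)^{\top}(W\circ\phi_s),\qquad U_s^*W=J_{-s}(D\phi_{-s})^{-1}(W\circ\phi_{-s}).
\]
Then
\begin{equation}\label{piola}
\curl U_s=U_{-s}^*\curl.
\end{equation}
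In particular, $U_s$ preserves $\cU_0$. The difference $U_s^*-U_{-s}$ is composition with $\phi_{-s}$
followed by multiplication by a smooth matrix of size $O(s)$. So it has norm $O(s)$ on $L^2$ and on $H^1$.
With $Q_s:=(U_s-U_{-s})/(2s)$, the identity \eqref{four} holds, and we estimate its terms.

(a) We have $U_{-s}^*(mu)=(m\circ\phi_s)U_su+O(s\|mu\|)$ in $L^2$. Therefore, as before,
\[
\Rt\langle mu,Q_su\rangle=-\frac12\int_{\supp X}(X\cdot\nabla m)|u|^2dx+O(\|mu\|\|u\|)+o(1)
\quad\text{as }s\to0.
\]

(b) Since $f\in H^1(\cO_d)^3$, we have $\|Q_s^*f\|\le CF$, and so $\langle f,Q_su\rangle=\cR$.

(c) By \eqref{piola}, $U_s^*\curl h=\curl U_{-s}h$ and $\curl U_{-s}W=U_s^*h$. Consequently,
\[
U_s^*PW-PU_{-s}W=\curl\big((U_{-s}-U_s^*)h\big)+\tau(U_s^*-U_{-s})W.
\]
By \eqref{basicM}, the right-hand side has norm at most $C|s|(\|mu\|+F)$. Now \eqref{sysM} with
$W'=Q_sW$ gives
\[
|\langle PW,Q_sv\rangle|\le F\|\curl Q_sW\|+C(\|mu\|+F)\|v\|.
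\]
Here $\|\curl Q_sW\|=\|Q_s^*h\|\le C\|h\|_{H^1(D)}$. So this term is at most $C\|mu\|\|u\|+|\cR|$.

(d) Let $\mathfrak a(W,W'):=\langle\curl W,\curl W'\rangle+\tau\langle W,W'\rangle$. By \eqref{piola} and the
bound for $U_s^*-U_{-s}$,
\[
\mathfrak a(W,U_sW)=\mathfrak a(U_{-s}W,W)+O(s)\,\mathfrak a(W,W).
\]
Hence $\tau|\Rt\langle PW,Q_sW\rangle|\le C\tau\mathfrak a(W,W)\le C\|mu\|\|u\|+|\cR|$.

This proves \eqref{virial} for the present system.

\emph{Step 4. Conclusion.} As in the proof of Theorem \ref{thm:est}, the estimates \eqref{X},
\eqref{conc} and \eqref{virial} give $\|u\|\le C_\tau F$ for large $\tau$. By \eqref{basicM}, the
norm of $(W_1,v)$ in $\cU_0\times K^\perp$ is at most $C_\tau F$. Since $T_0=T_\tau-\tau B$, the same is
true of its graph norm.
\end{proof}

\subsection{Discreteness of the transmission eigenvalues}

\begin{theorem}\label{thm:discM}
Assume {\rm(T)}. Then the transmission eigenvalues of \eqref{itpm} have finite multiplicity and no
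accumulation point in $\C$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:estM}, the pencil $T_\tau$ satisfies the hypotheses of Lemma \ref{lem:pencil}.
The assertion follows from Lemma \ref{lem:pencil}(i) and Lemma \ref{lem:red}.
\end{proof}

\begin{remark}{\rm
Outside a neighborhood of $\pa D$, the proofs of Theorems \ref{thm:disc} and \ref{thm:discM} use only
that $n$ is bounded and $\Rt n\ge n_0$. The interior may therefore be absorbing or discontinuous, and it may
contain regions where $n=1$. No unique continuation property of the interior medium is needed for these two theorems.}
\end{remark}

\end{document}
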